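\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}

\title{Almost-Sure Instability of Randomly Forced Shear Flows of the Two-Dimensional Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When white noise forces the Navier--Stokes equations on the two-dimensional torus through Fourier modes lying on one line, there is a laminar solution: a shear flow whose profile is an Ornstein--Uhlenbeck process. Hairer and Mattingly predicted that it is linearly unstable at small viscosity $\nu$. We prove this for the untruncated equations whenever at least two wavelengths are forced, and we find the rate. The transverse Lyapunov exponent satisfies $\lambda(\nu)=\lambda_*\nu^{-1/2}+o(\nu^{-1/2})$ as $\nu\to0$, where $\lambda_*>0$ is a Gaussian average of growth rates for Rayleigh's equation. Almost-sure nonlinear instability follows.
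\end{abstract}

\noindent Keywords: stochastic Navier--Stokes equations, degenerate forcing, Lyapunov exponent, Orr--Sommerfeld equation.

\section{Introduction}

A fluid driven by a shearing force has two parts. The mean profile responds directly to the force. Waves travelling along the profile are not forced, and they can remain at rest while the profile fluctuates. Whether they do so is a question of parametric stability.

We consider the vorticity equation
\begin{equation}\label{NS}
d\omega=(\nu\Delta\omega-{\cal K}\omega\cdot\nabla\omega)\,dt+Q\,dW,\qquad {\cal K}=\nabla^\perp\Delta^{-1},
\end{equation}
for mean zero functions in $L^2\bigl((\R/2\pi\Z)^2\bigr)$. The forced modes form a finite symmetric set ${\cal Z}\subset\Z^2\setminus\{0\}$. That is, $W$ is a standard Wiener process in the span $E$ of $\{\cos k\cdot x,\sin k\cdot x:k\in{\cal Z}\}$, and $Q$ is an invertible map of $E$ not depending on $\nu$.

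Hairer and Mattingly \cite{HM06} proved that \eqref{NS} has a unique invariant measure if ${\cal Z}$ contains two vectors of different lengths and generates $\Z^2$. Exponential mixing was proved in \cite{HM08}. When these hypotheses fail there is a proper invariant subspace. In \cite[Remark 2.4]{HM06} they predicted that it is linearly unstable for small $\nu$, and that further invariant measures should then appear. We settle the question of instability in the collinear case:
\begin{equation}\label{coll}
\mbox{${\cal Z}$ lies on a line and contains two vectors of different lengths.}
\end{equation}
The nonlinear term then vanishes on $E$, so \eqref{NS} has the \emph{laminar solution}
\begin{equation}\label{lam sol}
\bar\omega(t)=\nu^{-1/2}z(\nu t),\qquad dz=\Delta z\,dt+Q\,d\widetilde W,
\end{equation}
where $\widetilde W$ is a rescaling of $W$. The process $z$ has a Gaussian stationary law $\mu_E$ which does not depend on $\nu$.

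Problems of this kind have been solved in finite dimensions. See Coti Zelati and Hairer \cite{CZH} for the Lorenz system, and Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} for the Lorenz 96 model. The closest work is that of Hairer and Stacy \cite{HS}, who obtain precise asymptotics of transverse Lyapunov exponents, and non-uniqueness of invariant measures, for several fluid models including Galerkin truncations of \eqref{NS}. Formulas which average a frozen growth rate over a slow environment are also known for cooperative systems \cite{BLSS}.

For the partial differential equation, a perturbation may escape to high wavenumbers and be destroyed by viscosity. This difficulty has been treated using noise in infinitely many modes \cite{HR,HPRY,LLL,PSR}. Those papers give finiteness of exponents and ergodicity of projective processes, but they do not determine the sign of the exponent for \eqref{NS} and they do not cover \eqref{coll}.

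A similar structure appears in the analysis by Baxendale and Namachchivaya \cite{BN} of a pendulum hanging from a randomly forced block. They treat the unforced subsystem as a linear equation excited by an Ornstein--Uhlenbeck process. Its direction can be steered by an excursion of the forced subsystem with prescribed endpoints. Hypoellipticity turns this into an almost-sure statement, and Khas'minskii's formula \cite{Khas} gives the exponent. We follow them in allowing a general Ornstein--Uhlenbeck excitation, with the profile in place of the block. The excitation is now large, so their small noise expansion is not available. Instead we use a quantitative form of steering, at a cost nearly linear in the wavenumber, and we replace hypoellipticity by a dimension-free estimate for entire functions of a Gaussian path. The use of noise to return mass to low wavenumbers is due to \cite{HR,HPRY}, and analyticity in the noise is used qualitatively in \cite{PSR}.

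Sections \ref{sec stab} and \ref{sec gen} reduce the linearized equation to a family of randomly excited Orr--Sommerfeld equations. Section \ref{sec Khas} shows that the exponent of each is attained from every initial condition. The main results are in Section \ref{sec small}. There we show
\begin{equation}\label{main}
\lim_{\nu\to0}\sqrt\nu\,\lambda(\nu)=\max_\Gamma\int_E s_\Gamma(z)\,d\mu_E(z)>0,
\end{equation}
where $\Gamma$ labels the classes of interacting Fourier modes and $s_\Gamma(z)$ is the inviscid growth rate of the steady shear $z$ in the class $\Gamma$. We deduce that the laminar solution is nonlinearly unstable, and that there is no exponential convergence to it uniformly on bounded sets. We do not prove the existence of a second invariant measure. Sections \ref{sec erg}--\ref{sec NS} contain the proofs.

\section{Stability of the laminar solution}\label{sec stab}

Write ${\cal Z}=\{jp:j\in J\}$, where $p\in\Z^2$ and $J=-J$ is a set of non-zero integers with greatest common divisor 1. By \eqref{coll}, $J$ has at least two positive elements. Linearizing \eqref{NS} along \eqref{lam sol} gives
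\begin{equation}\label{lin}
\partial_tw=\nu\Delta w+L(\bar\omega(t))w,\qquad L(z)w=-{\cal K}z\cdot\nabla w-{\cal K}w\cdot\nabla z.
\end{equation}
For $z=\sum_{j\in J}z_je^{ijp\cdot x}$ we have
\begin{equation}\label{Lz}
L(z)e^{ik\cdot x}=-\frac{p^\perp\cdot k}{|p|^2}\sum_{j\in J}\frac{z_j}{j}\Bigl(1-\frac{j^2|p|^2}{|k|^2}\Bigr)e^{i(k+jp)\cdot x}.
\end{equation}
Modes on the line $\R p$ obey the heat equation. Let $\Pi$ be the projection onto the remaining modes. These split into classes $\Gamma=k+\Z p$, each of which spans an invariant subspace ${\cal H}_\Gamma$.

For stationary $\bar\omega$, let $\lambda(\nu)$ and $\lambda_\Gamma(\nu)$ be the almost-sure exponential growth rates of the norm of the solution operator of \eqref{lin}, on the range of $\Pi$ and on ${\cal H}_\Gamma$ respectively. They exist by the subadditive ergodic theorem. Define
$$
s_\Gamma(z)=\max\bigl\{\Re\xi:\xi\in\operatorname{spec}\bigl(L(z)|_{{\cal H}_\Gamma}\bigr)\bigr\}.
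$$

Let $\ell_\Gamma$ be the distance from $\Gamma$ to $\R p$. The transport term is skew, so on ${\cal H}_\Gamma$ we have $\Re\langle L(z)w,w\rangle\le\|\nabla z\|_\infty\|w\|^2/\ell_\Gamma$. Hence
\begin{equation}\label{upper}
s_\Gamma(z)\le\frac{C|z|}{\ell_\Gamma},\qquad \lambda_\Gamma(\nu)\le-\nu\ell_\Gamma^2+\frac{C}{\sqrt\nu\,\ell_\Gamma}.
\end{equation}
The second bound, with $\ell$ in place of $\ell_\Gamma$, holds on the sum of all the spaces with $\ell_\Gamma\ge\ell$. Only finitely many classes have $\ell_\Gamma<\ell$. Therefore $\lambda(\nu)=\max_\Gamma\lambda_\Gamma(\nu)$, and $\lambda(\nu)<0$ for large $\nu$.

\section{A more general linear system}\label{sec gen}

Fix $J$ as above and real numbers $a\ne0$ and $\vartheta$. On $L^2(\R/2\pi\Z)$, with orthonormal basis $e_n=e^{iny}$, let
$$
D=-(\partial_y+i\vartheta)^2+a^2,\qquad De_n=d_ne_n,\qquad d_n=(n+\vartheta)^2+a^2.
$$
Let ${\cal P}_\C$ be the complex span of $\{e_j:j\in J\}$ and let ${\cal P}$ consist of its real valued elements. For $U\in{\cal P}_\C$ define the Rayleigh operator
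$$
R(U)=-i\bigl(U+U''D^{-1}\bigr).
$$
It is linear in $U$ and satisfies $\|R(U)\|\le C|U|$ and
\begin{equation}\label{ladder}
R(e_j)e_n=-i(1-j^2/d_n)e_{n+j}.
\end{equation}
Let $s(U)$ be the largest real part of a point in its spectrum. For $U\in{\cal P}$ the essential spectrum is the range of $-iU$, so $s(U)\ge0$.

Now let $U(t)$ solve $dU=AU\,dt+B\,dW$ in ${\cal P}$, where the eigenvalues of $A$ have negative real parts and $B$ is invertible. Denote its stationary law by $\mu$. For $\sigma>0$ consider
\begin{equation}\label{OS}
\dot w=-Dw+\sigma R(U(t))w,
\end{equation}
with solution operator $S(t)$. For stationary $U$ put
\begin{equation}\label{Lam}
\Lambda(\sigma)=\lim_{t\to\infty}\frac1t\E\log\|S(t)\|=\inf_{t>0}\frac1t\E\log\|S(t)\|.
\end{equation}
In statements about \eqref{OS}, constants $c$ and $C$ depend only on $J,a,\vartheta,A,B$.

To recover \eqref{lin} on the class $\Gamma=k+\Z p$, identify $e^{i(k+np)\cdot x}$ with $e_n$ and take
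$$
a=\frac{p^\perp\cdot k}{|p|^2},\qquad\vartheta=\frac{p\cdot k}{|p|^2},\qquad U=\frac{a}{|p|^2}\sum_{j\in J}\frac{z_j}{ij}e_j.
$$
Then $L(z)=|p|^2R(U)$ by \eqref{Lz}. In the time variable $\nu|p|^2t$, equation \eqref{lin} becomes \eqref{OS} with $\sigma=\nu^{-3/2}$. Thus
\begin{equation}\label{dict}
\lambda_\Gamma(\nu)=\nu|p|^2\Lambda(\nu^{-3/2}),\qquad s_\Gamma(z)=|p|^2s(U).
\end{equation}

\section{Khas'minskii's decomposition}\label{sec Khas}

Write $\hat w=w/\|w\|$, and let $N(w)=\langle D\hat w,\hat w\rangle^{1/2}$ be the mean wavenumber of $w$. Along a solution of \eqref{OS},
\begin{equation}\label{Khas}
\frac d{dt}\log\|w\|=-N^2+\sigma\Re\langle R(U)\hat w,\hat w\rangle
\end{equation}
and
\begin{equation}\label{Ndot}
\frac d{dt}N^2=-2\|(D-N^2)\hat w\|^2+2\sigma\Re\langle R(U)\hat w,(D-N^2)\hat w\rangle\le C\sigma^2|U|^2.
\end{equation}
The direction $\hat w$ moves on a sphere which is not compact, and the right side of \eqref{Khas} is not bounded below. Nevertheless its time average does not depend on the initial condition.

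\begin{proposition}\label{prop erg}
For every $\sigma>0$, every $U(0)\in{\cal P}$ and every $w\neq0$ we have $t^{-1}\log\|S(t)w\|\to\Lambda(\sigma)$ almost surely.
\end{proposition}

The proof is in Section \ref{sec erg}.

\section{Small viscosity}\label{sec small}

\begin{theorem}\label{thm gen}
For the system \eqref{OS},
$$
\lim_{\sigma\to\infty}\frac{\Lambda(\sigma)}{\sigma}=\int_{\cal P}s(U)\,d\mu(U).
$$
\end{theorem}

The proof is in Section \ref{sec gen proof}. The theorem says that, to leading order, the perturbation collects the full inviscid growth rate while the profile is unstable and loses nothing while it is stable.

\begin{theorem}\label{thm NS}
Assume \eqref{coll}. For every class $\Gamma$,
$$
\lim_{\nu\to0}\sqrt\nu\,\lambda_\Gamma(\nu)=\int_Es_\Gamma(z)\,d\mu_E(z).
$$
Moreover \eqref{main} holds. In particular $\lambda(\nu)>0$ for all sufficiently small $\nu$.
\end{theorem}

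\subsection{The nonlinear equation}

Let $\bar\omega$ be stationary. Fix a real $w_0=\Pi w_0$ having a non-zero component in a class with $\lambda_\Gamma(\nu)=\lambda(\nu)$. Let $\omega^\delta$ solve \eqref{NS} with $\omega^\delta(0)=\bar\omega(0)+\delta w_0$.

\begin{corollary}\label{cor}
Assume \eqref{coll}, and let $\nu$ be so small that $\lambda=\lambda(\nu)>0$.

(i) There is a non-random $\delta_*>0$ such that, almost surely,
$$
\limsup_{\delta\to0}\,\sup_{t\ge0}\|\Pi\omega^\delta(t)\|\ge\delta_*.
$$

(ii) For solutions of \eqref{NS} with non-random initial conditions,
$$
\lim_{t\to\infty}\frac1t\log\sup_{\|\omega(0)\|\le1}\E\min\bigl(1,\|\Pi\omega(t)\|\bigr)=0.
$$
\end{corollary}

By (ii), the exponential mixing theorem of \cite{HM08} is false under \eqref{coll} at small viscosity. Theorem \ref{thm NS} and Corollary \ref{cor} are proved in Section \ref{sec NS}.

\section{Proof of Proposition \ref{prop erg}}\label{sec erg}

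The results of this section are stated in the quantitative form needed for Theorem \ref{thm gen}.

\subsection{Controllability}

Call a step $n\to n+j$, with $j\in J$, \emph{admissible} if $d_n\ne j^2$. Since $d_n\to\infty$, we have $|1-j^2/d_n|\ge c$ for all admissible steps.

\begin{lemma}\label{lem path}
For all $k,k'\in\Z$ there is a path from $k$ to $k'$ of $r$ admissible steps, where $1\le r\le C(1+|k|+|k'|)$.
\end{lemma}

\begin{proof}
A step of size $j$ from $n$ is admissible if $|n+\vartheta|\ge|j|$. Since $\gcd J=1$, any two consecutive integers sufficiently far from $-\vartheta$ are joined in both directions by paths of bounded length. So it suffices to show that every integer can be reached from every other.

Given $n$, choose a positive $j\in J$ with $j^2\neq d_n$. Repeated steps of size $j$ away from $-\vartheta$ are admissible, and they lead to the far region on the same side as $n$. (If $n=-\vartheta$, either side can be used.) Conversely $n$ is reached from that region by steps of size $j_*=\max J$. Finally there are $j_*\ge2$ integers with $0<n+\vartheta\le j_*$, and their values $d_n$ are distinct. From one of them the step $-j_*$ is admissible, and it leads to the side $n+\vartheta\le0$. The opposite crossing is symmetric.
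\end{proof}

For $V\in L^2([0,\tau];{\cal P}_\C)$ let $S^V$ be the solution operator of \eqref{OS} at time $\tau$, with $V$ in place of $U$. By the Dyson series it is an entire function of $V$.

\begin{proposition}\label{prop cont}
Let $w$ and $f$ be unit vectors and let $\tau>0$.

(i) There is a step function $V$ with $\langle S^Vw,f\rangle\ne0$.

(ii) Suppose $\sigma\ge1$, $K\ge2$, $\tau\le K^{-2}$, $N(w)\le K$ and $\sum_ne^{2|n|}|f_n|^2\le e^{2K}$. Then $V$ can be chosen with $|V|\le C$, with at most $CK$ jumps, and with
$$
|\langle S^Vw,f\rangle|\ge\tau^{CK}.
$$
\end{proposition}

\begin{proof}
Choose $k,k'$ with $w_kf_{k'}\ne0$. In case (ii), Chebyshev's inequality lets us take $|k|,|k'|\le CK$ and $|w_kf_{k'}|\ge c/K$. Let $j_1,\dots,j_r$ be the steps of a path from Lemma \ref{lem path}, and put $\delta=\tau/(r+1)$. For $0\le u\le\delta$ and $\zeta\in\C^r$ define
$$
V=\zeta_1e_{j_1}1_{[u,u+\delta)}+\sum_{l=2}^r\zeta_le_{j_l}1_{[l\delta,(l+1)\delta)}.
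$$
In the Dyson series, the coefficient of $\zeta_1\cdots\zeta_r$ comes from histories which start at some $n$ and make one jump in each interval. Such a history visits $n_l=n+j_1+\dots+j_l$, with $n_0=n$. Delaying the first jump by $u$ multiplies its viscous factor by $\exp(u(d_{n_1}-d_n))$. So, by \eqref{ladder}, this coefficient in $\langle S^Vw,f\rangle$ is
\begin{equation}\label{coef}
(-i\sigma\delta)^re^{u(2j_1\vartheta+j_1^2)}\Psi(2j_1u),\qquad\Psi(\xi)=\sum_nc_ne^{n\xi},
\end{equation}
where
$$
c_n=w_n\overline{f_{n_r}}\,H_n\prod_{l=1}^r\bigl(1-j_l^2/d_{n_{l-1}}\bigr).
$$
Here $H_n$ is the viscous factor for $u=0$, averaged over the jump times. It lies between $\min_le^{-\tau d_{n_l}}$ and $\max_le^{-\tau d_{n_l}}$. Thus $\Psi$ is entire, and it is not identically zero because $c_k\neq0$. This proves (i).

In case (ii) we have $r\le CK$, and therefore
$$
\sum_n|c_n|e^{|n|}\le e^{CK},\qquad|c_k|\ge e^{-CK}.
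$$
So $|\Psi|\le e^{CK}$ on the strip $|\Re\xi|\le1$, and $|\Psi|\ge e^{-CK}$ at some point of $[-i\pi,i\pi]$. Let $I$ be the real segment from $0$ to $\delta\operatorname{sgn}j_1$. Its harmonic measure in the slit strip, seen from that point, is at least $c/\log(1/\delta)$. The two-constants theorem gives $\sup_I|\Psi|\ge\delta^{CK}$. By Cauchy's inequality, the modulus of \eqref{coef} is at most the maximum of $|\langle S^Vw,f\rangle|$ over $|\zeta_1|=\dots=|\zeta_r|=1$. Since $\delta\ge\tau^C$, this proves (ii).
\end{proof}

\subsection{From controls to sample paths}

For $x:[0,1]\to{\cal P}_\C$ write $x(r)=\sum_{n\ge1}x_n\sqrt2\sin\pi nr$ and $\|x\|_\theta^2=\sum n^{2\theta}|x_n|^2$. Thus $\|\cdot\|_0$ is the $L^2$ norm and $\|\cdot\|_1$ is a norm for $H_0^1$. Functions of bounded variation have $\|x\|_{1/4}<\infty$.

Let $X$ be a centered Gaussian path with values in ${\cal P}$, and suppose
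\begin{equation}\label{gauss}
\E\|X\|_{1/4}^2\le C_0,\qquad|x|_{\rm CM}\le C_0\|x\|_1\quad\mbox{for real }x,
\end{equation}
where $|\cdot|_{\rm CM}$ is its Cameron--Martin norm. Then $\PP(\|X\|_{1/4}>u)\le2e^{-cu^2}$, with $c$ depending only on $C_0$.

We use the inequality of Carbery and Wright \cite[Theorem 8]{CW}: a polynomial $P$ of degree at most $q$ in a Gaussian vector satisfies
\begin{equation}\label{CW}
\PP\bigl(|P|\le u\,(\E|P|^2)^{1/2}\bigr)\le Cq\,u^{1/q}
\end{equation}
with an absolute constant. It extends to continuous polynomials on $L^2$ by finite dimensional approximation.

\begin{lemma}\label{lem small}
There are $m_*$ and $C$, depending only on $C_0$, with the following property. Let $m\ge m_*$, and let $F$ be entire on $L^2([0,1];{\cal P}_\C)$ with
$$
|F(x)|\le\exp\bigl(m^{7/8}\|x\|_0\bigr).
$$
Suppose $|F(h)|\ge e^{-m}$ for some complex $h$ with $\|h\|_{1/4}\le m^{1/32}$. Then
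$$
\E\log|F(x_0+X)|\ge-Cm
$$
for every real $x_0$ with $\|x_0\|_{1/4}\le m^{1/32}$.
\end{lemma}

\begin{proof}
Put $\kappa=2320$. We will show that, for large $m$,
\begin{equation}\label{tail}
\PP\bigl(|F(x_0+X)|\le e^{-8\kappa m}\bigr)\le m^{-3}.
\end{equation}
The hypotheses remain true when $m$ is increased, so the lemma follows by integrating this tail bound.

Suppose \eqref{tail} fails. Let $\zeta=m^{-8}$ and $q=\lceil\kappa m/\log m\rceil$. Then $q\le m$ and $e^{-8\kappa m}\le m^{-7q}$. If $X'$ is an independent copy of $X$, then $\sqrt{1-\zeta^2}X'+\zeta X$ has the law of $X$. Conditioning on $X'$, we find a real $y$ with $\|y\|_{1/4}\le2m^{1/32}$ and
$$
\PP\bigl(|F(y+\zeta X)|\le m^{-7q}\bigr)\ge m^{-3}/2.
$$

\emph{Step 1: $F$ is small in mean square near $y$.} Let $P$ be the Taylor polynomial of degree $q$ of $x\mapsto F(y+\zeta x)$. Cauchy's inequality for $\xi\mapsto F(y+\xi\zeta x)$ on $|\xi|=m^7$ gives
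$$
|F(y+\zeta x)-P(x)|\le m^{-7q}e^{m+\|x\|_0}.
$$
Hence $|P(X)|\le2e^{2m}m^{-7q}$ with probability at least $m^{-3}/4$. By \eqref{CW},
$$
(\E|P(X)|^2)^{1/2}\le(Cqm^3)^q\,2e^{2m}m^{-7q}\le2e^{2m}m^{-2q}.
$$
Therefore $(\E|F(y+\zeta X)|^2)^{1/2}\le e^{(3-2\kappa)m}$.

\emph{Step 2: a smoothed version of $F$ is small on a large set.} Define the entire function $G(x)=e^{-2m}\E F(y+\zeta X+x)$. The growth bound gives
\begin{equation}\label{Gbd}
|G(x)|\le\exp\bigl(-m+m^{7/8}\|x\|_0\bigr),
\end{equation}
so $|G(x)|\le1$ for $\|x\|_0\le m^{1/8}$. The Cameron--Martin formula extends analytically to complex shifts. For $\|x\|_1\le\zeta$ its density has $L^2$ norm at most $e^{C_0^2/2}$, so Step 1 gives $|G(x)|\le e^{-\kappa m}$ for such $x$.

For $\|x\|_1\le m^{1/16}$, apply the three circles theorem to $\xi\mapsto G(\xi x)$ with radii $m^{-9}$, $1$ and $m^{1/16}$. This gives $|G(x)|\le e^{-\kappa m/145}$.

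Next let $x$ be a finite sine sum with $\|x\|_{1/4}\le m^{1/16}$, and let $x^\xi$ have coefficients $n^{1/4-\xi}x_n$. Then $\|x^\xi\|_{\Re\xi}=\|x\|_{1/4}$. The three lines theorem for $G(x^\xi)$ on $0\le\Re\xi\le1$, evaluated at $\xi=1/4$, gives
\begin{equation}\label{Gsmall}
|G(x)|\le e^{-\kappa m/580}=e^{-4m}.
\end{equation}
By continuity this holds whenever $\|x\|_{1/4}\le m^{1/16}$.

\emph{Step 3: removing the smoothing.} The law of $X+iX'$ is invariant under multiplication by $e^{i\alpha}$, so the mean value property gives
$$
F(h)=\E F\bigl(h+\zeta(X+iX')\bigr)=e^{2m}\E G(h-y+i\zeta X').
$$
Use \eqref{Gsmall} on the event $\zeta\|X'\|_{1/4}\le1$. Use \eqref{Gbd} on its complement, which has probability at most $2e^{-cm^{16}}$. We obtain $|F(h)|\le2e^{-2m}$, a contradiction.
\end{proof}

\subsection{The almost-sure limit}

\noindent{\it Proof of Proposition \ref{prop erg}}. We may assume $\|w\|=1$. The law of $\{U(t):t\ge1\}$ is absolutely continuous with respect to the stationary law. So the norm of the solution operator $S(1,n)$ from time 1 to time $n$ grows at rate $\Lambda(\sigma)$ almost surely, and there is nothing more to prove if $\Lambda(\sigma)=-\infty$.

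Otherwise we use the multiplicative ergodic theorem for compact operators \cite{Rue}. It gives a proper closed subspace, measurable with respect to $\{U(t):t\ge1\}$, such that every vector outside it grows at rate $\Lambda(\sigma)$ under $S(1,n)$. Choose measurably a unit vector $f$ orthogonal to this subspace.

Conditionally on $\{U(t):t\ge1\}$, the path $U|_{[0,1]}$ is a smooth function plus a centered Ornstein--Uhlenbeck bridge. The bridge satisfies \eqref{gauss}: its sine coefficients have variance $O(n^{-2})$, and its Cameron--Martin norm on $H^1_0$ is $\|B^{-1}(\dot x-Ax)\|_0$. The function $F(V)=\langle S^Vw,f\rangle$, with $\tau=1$, satisfies $|F(V)|\le e^{C\sigma\|V\|_0}$. By Proposition \ref{prop cont}(i) it is non-zero at some step function. Lemma \ref{lem small}, with $m$ large, shows that $\langle S(1)w,f\rangle\ne0$ almost surely.

This gives the limit along the integers. By \eqref{Khas}, the increase of $\log\|w\|$ over any subinterval of $[n,n+1]$ is at most $C\sigma\sup_{[n,n+1]}|U|=o(n)$, and the full limit follows. \qed

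\section{Proof of Theorem \ref{thm gen}}\label{sec gen proof}

\subsection{The frozen operator}

For $U\in{\cal P}$ and $0<\eta\le1$ let ${\cal A}_\eta(U)=R(U)-\eta D$. This operator has compact resolvent. Let $s_\eta(U)$ be the largest real part of its eigenvalues. The next lemma shows in particular that eigenvalues exist.

\begin{lemma}\label{lem frozen}
Let $U\in{\cal P}$.

(i) For each $t>0$, $\limsup_{\eta\to0}\|e^{t{\cal A}_\eta}\|\le\|e^{tR}\|+2$. For each $\eps>0$, the quantity
$$
M_\eta(U)=\sup_{t\ge0}e^{-(s(U)+\eps)t}\|e^{t{\cal A}_\eta}\|
$$
stays bounded as $\eta\to0$.

(ii) $\liminf_{\eta\to0}s_\eta(U)\ge s(U)$.

(iii) $|s_\eta(U)|\le C(1+|U|)$ for $0<\eta\le1$.
\end{lemma}

The persistence of unstable eigenvalues under small viscosity is well known, see \cite{SF}. We also need (ii) for stable profiles.

\begin{proof}
Write $R=R_0+R_1$, where $R_0=-iU$ is skew-adjoint and $R_1=-iU''D^{-1}$ is trace class.

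(i) By Duhamel's formula,
$$
e^{t{\cal A}_\eta}-e^{t(R_0-\eta D)}=\int_0^te^{(t-u)(R_0-\eta D)}R_1e^{u{\cal A}_\eta}\,du.
$$
Both semigroups and their adjoints converge strongly as $\eta\to0$, and $R_1$ is compact. So the right side converges in norm to $e^{tR}-e^{tR_0}$. Since $e^{t(R_0-\eta D)}$ is a contraction, the first claim follows. For the second, choose $t$ with $\|e^{tR}\|+2<e^{(s+\eps)t}$ and use the semigroup property.

(ii) Suppose $s(U)>0$. In $\Re\xi>0$ the spectrum of ${\cal A}_\eta$ consists of the zeros of
$$
\det\bigl(I-(\xi-R_0+\eta D)^{-1}R_1\bigr),
$$
and the same is true for $R$ with $\eta=0$. The resolvent converges strongly and has norm at most $1/\Re\xi$, so these determinants converge locally uniformly. Hurwitz's theorem gives the claim.

It remains to show $\liminf s_\eta\ge0$. We use standard facts about trace ideals \cite{Sim}. The $r$th term of the Dyson series for $e^{t{\cal A}_\eta}$ is the integral, over a simplex of volume $t^r/r!$, of
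$$
e^{-t_r\eta D}R\cdots Re^{-t_0\eta D},\qquad t_0+\dots+t_r=t.
$$
By H\"older's inequality this product has trace norm at most $\|R\|^r\tr e^{-t\eta D}$. Write $U=\sum U_je_j$ and $n_l=n+j_1+\dots+j_l$. The trace of the product is
$$
\sum_{j_1+\dots+j_r=0}\ \sum_{n\in\Z}\exp\Bigl(-\eta\sum_{l=0}^rt_ld_{n_l}\Bigr)\prod_{l=1}^r(-iU_{j_l})\bigl(1-j_l^2/d_{n_{l-1}}\bigr).
$$
After multiplication by $\sqrt\eta$ the sum over $n$ is a Riemann sum, and the limit is $\sqrt{\pi/t}$ times the mean of $(-iU)^r$. By dominated convergence,
$$
\sqrt\eta\,\tr e^{t{\cal A}_\eta}\to\sqrt{\pi/t}\;\phi(t),\qquad\phi(t)=\frac1{2\pi}\int_0^{2\pi}e^{-itU(y)}\,dy.
$$
For $t>1$, Lidskii's theorem and Weyl's inequality give
\begin{equation}\label{trace}
|\tr e^{t{\cal A}_\eta}|\le e^{(t-1)s_\eta}\|e^{{\cal A}_\eta}\|_{\rm tr}\le e^{(t-1)s_\eta}e^{\|R\|}\tr e^{-\eta D}.
\end{equation}
Therefore $\liminf_{\eta\to0}e^{(t-1)s_\eta}\ge e^{-\|R\|}t^{-1/2}|\phi(t)|$.

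Now $\phi$ is the Fourier transform of a compactly supported probability measure. It cannot decay exponentially, because the measure would then have a real analytic density. Hence $\limsup_{t\to\infty}t^{-1}\log|\phi(t)|=0$, and $\liminf s_\eta\ge0$.

(iii) Clearly $s_\eta\le\|R\|$. If $\|R\|\le1/10$, the Dyson series gives
$$
|\tr e^{2{\cal A}_\eta}|\ge(2-e^{1/5})\tr e^{-2\eta D}\ge c\tr e^{-\eta D},
$$
so $s_\eta\ge-C$ by \eqref{trace}. In general use $s_\eta(U)=\rho\,s_{\eta/\rho}(U/\rho)$ with $\rho=1+10\|R(U)\|$.
\end{proof}

From now on $\eta=1/\sigma$.

\subsection{The upper bound}

Fix $t>0$. Since $U$ has continuous paths, $S(t/\sigma)-e^{t{\cal A}_\eta(U(0))}\to0$ in norm as $\sigma\to\infty$. Also $\log\|S(t/\sigma)\|\le Ct\sup_{[0,1]}|U|$ for $\sigma\ge t$. So \eqref{Lam}, Fatou's lemma and Lemma \ref{lem frozen}(i) give
$$
\limsup_{\sigma\to\infty}\frac{\Lambda(\sigma)}\sigma\le\frac1t\int\log\bigl(\|e^{tR(U)}\|+2\bigr)\,d\mu(U).
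$$
The right side tends to $\int s\,d\mu$ as $t\to\infty$, by dominated convergence.

\subsection{Growth over one time step}

Put $T=\sigma^{-1/4}$. This is short enough for the profile to be almost constant, while the expected growth $\sigma T$ is much larger than the viscous wavenumber $\sqrt\sigma$.

\begin{proposition}\label{prop step}
There are $C_1$ and $C$ such that the following holds for all large $\sigma$. Let $U(0)=U_0$ and $\rho=1+|U_0|$. Suppose $M\ge1$ and $\|e^{t{\cal A}_\eta(U_0)}\|\le Me^{\bar st}$ for all $t\ge0$. Suppose also that
\begin{equation}\label{m0}
m_0\ge\max\Bigl\{3\sigma T\bigl(\bar s-s_\eta(U_0)\bigr),\ C_1M^{8/7}\sigma^{5/7},\ (\sigma\rho)^{5/8},\ \rho^{32}\Bigr\}.
\end{equation}
Then for every unit vector $w$ with $N(w)<\infty$,
$$
\E\log\|S(T)w\|\ge\sigma T\bar s-C\bigl(m_0+N(w)^{5/4}\bigr).
$$
\end{proposition}

\begin{proof}
Let $m=m_0+N(w)^{5/4}$. Let $f$ be a unit eigenvector of ${\cal A}_\eta(U_0)^*$ whose eigenvalue has real part $s_\eta=s_\eta(U_0)$.

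We first bound the tail of $f$. Let $g_n=e^{\min(|n|,n_*)}$. Pair the eigenvalue equation with $(g_n^2f_n)$ and take real parts. Since $R(U_0)$ is a band matrix with entries $O(\rho)$, Lemma \ref{lem frozen}(iii) gives
$$
\sum d_ng_n^2|f_n|^2\le C\sigma\rho\sum g_n^2|f_n|^2.
$$
So at least half of the last sum comes from indices with $d_n\le2C\sigma\rho$. Letting $n_*\to\infty$ we get $\sum e^{2|n|}|f_n|^2\le e^{C\sqrt{\sigma\rho}}$. Thus Proposition \ref{prop cont}(ii) applies with
$$
K=C\bigl(N(w)+\sqrt{\sigma\rho}\bigr)\le Cm^{4/5},\qquad\tau=m^{-20}<T.
$$
Let $V$ be the control which it provides.

For $x\in L^2([0,1];{\cal P}_\C)$ let $S_x$ be the solution operator at time $T$ for the profile $U_0+\sqrt T\,x(t/T)$. Define
$$
F(x)=M^{-1}e^{-\sigma T\bar s}\langle S_xw,f\rangle.
$$
We check the hypotheses of Lemma \ref{lem small}. The Dyson series about the frozen semigroup gives
$$
|F(x)|\le\exp\bigl(CM\sigma T^{3/2}\|x\|_0\bigr).
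$$
Here $CM\sigma T^{3/2}=CM\sigma^{5/8}\le m^{7/8}$ if $C_1$ is large.

Let $h$ correspond to the profile which equals $V$ on $[0,\tau]$ and $U_0$ afterwards. Since $f$ is an eigenvector of the adjoint,
$$
|F(h)|\ge M^{-1}e^{-\sigma T\bar s}e^{\sigma(T-\tau)s_\eta}\tau^{CK}.
$$
We have $M\le m$ and $\sigma\tau|s_\eta|\le1$, so
$$
-\log|F(h)|\le\log m+m/3+1+Cm^{4/5}\log m\le m.
$$
Each of $\rho$, $K$ and $1/T$ is at most $m$. So $h$ has $L^1$ norm at most $Cm^{-17}$, and its supremum and total variation are at most $Cm^2$. Therefore
$$
|h_n|\le C\min(m^{-17},m^2/n)\le Cm^{-3/8}n^{-7/8},
$$
which gives $\|h\|_{1/4}\le1$.

The true profile corresponds to $x=x_0+X$. Here $x_0(r)=T^{-1/2}(e^{TrA}-I)U_0$, and $X$ solves $dX=TAX\,dr+B\,dW'$ with $X(0)=0$, for a Wiener process $W'$. We have $\|x_0\|_{1/4}\le C\sqrt T\rho\le m^{1/32}$. Integration by parts gives $\E|X_n|^2\le Cn^{-2}$, and $|x|_{\rm CM}=\|B^{-1}(\dot x-TAx)\|_0$ on $H^1_0$. So \eqref{gauss} holds uniformly in $T\le1$.

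Lemma \ref{lem small} now gives $\E\log|F(x_0+X)|\ge-Cm$. The result follows because $\|S(T)w\|\ge e^{\sigma T\bar s}|F(x_0+X)|$.
\end{proof}

\subsection{The lower bound}

Fix $\eps>0$ and let
$$
{\cal G}_\sigma=\bigl\{U:\ |U|\le\log\sigma,\ M_\eta(U)\le\log\sigma,\ s_\eta(U)\ge s(U)-\eps\bigr\}.
$$
By Lemma \ref{lem frozen}, each $U$ belongs to ${\cal G}_\sigma$ for all large $\sigma$. For large $\sigma$, condition \eqref{m0} is satisfied by the following choices:
$$
\begin{array}{llll}
\bar s=s(U_0)+\eps,&M=\log\sigma,&m_0=6\eps\sigma T&\mbox{ if }U_0\in{\cal G}_\sigma,\\[1ex]
\bar s=\|R(U_0)\|,&M=1,&m_0=C\rho^{32}\sigma T&\mbox{ if }U_0\notin{\cal G}_\sigma.
\end{array}
$$
The second line uses Lemma \ref{lem frozen}(iii). By dominated convergence, the integral of $\rho^{32}$ over the complement of ${\cal G}_\sigma$ with respect to $\mu$ tends to zero.

Take $U$ stationary. Put $w(t)=S(t)e_0$, $N(t)=N(w(t))$ and $y(t)=\E\log\|w(t)\|$. By \eqref{Khas} and \eqref{Ndot}, $y$ is finite and continuous. The Markov property and Proposition \ref{prop step} give, for large $\sigma$ and all $t\ge0$,
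\begin{equation}\label{step}
y(t+T)-y(t)\ge\sigma T\Bigl(\int s\,d\mu-C\eps\Bigr)-C\,\E N(t)^{5/4}.
\end{equation}

The loss in \eqref{step} grows more slowly than $N^2$, so Khas'minskii's identity \eqref{Khas} can absorb it. Indeed \eqref{Khas} gives
$$
\int_0^{t_1}\E N(t)^2\,dt\le C\sigma t_1-y(t_1),
$$
and it gives $y(t)\le y(t_1)+C\sigma T$ for $t_1\le t\le t_1+T$. Also $N^{5/4}\le\sigma^{5/8}+\sigma^{-3/8}N^2$. Integrating \eqref{step} over $0\le t\le t_1$ we obtain
$$
\bigl(T-C\sigma^{-3/8}\bigr)y(t_1)\ge t_1\Bigl(\sigma T\Bigl(\int s\,d\mu-C\eps\Bigr)-C\sigma^{5/8}\Bigr)-O(1)
$$
as $t_1\to\infty$. Since $\limsup y(t_1)/t_1\le\Lambda(\sigma)$, this gives
$$
\bigl(1-C\sigma^{-1/8}\bigr)\frac{\Lambda(\sigma)}\sigma\ge\int s\,d\mu-C\eps-C\sigma^{-1/8}.
$$
Let $\sigma\to\infty$ and then $\eps\to0$. This completes the proof of Theorem \ref{thm gen}. \qed

\section{Proofs for the Navier--Stokes equations}\label{sec NS}

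\subsection{An unstable profile}

The instability of sinusoidal shears goes back to Meshalkin and Sinai \cite{MS}; see \cite{FSV} for the Euler equations. We include a short proof valid for every direction $p$. The use of an indefinite conserved form for such problems is standard, see \cite{LZ}.

\begin{lemma}\label{lem unst}
There is a class $\Gamma$ with $\int s_\Gamma\,d\mu_E>0$.
\end{lemma}

\begin{proof}
Let $j=\max J\ge2$. Let $k\in\{(1,0),(0,1)\}$ be not parallel to $p$, and take $\Gamma=k+\Z p$. Then $|k|<|jp|$, and $|k+njp|\neq|jp|$ for all $n$. For $n=\pm1$ this holds because the squares differ by an odd integer, and for $|n|\ge2$ it follows from the triangle inequality.

So, in the notation of Section \ref{sec gen}, the operator $G=I-j^2D^{-1}$ is boundedly invertible on the closed span of $\{e_{nj}\}$, and it has a finite positive number of negative eigenvalues there. For $U=\cos jy$ this span is invariant and $R(U)=-iUG$. The operator $UG$ is self-adjoint for the form $\langle G\cdot,\cdot\rangle$. By Pontryagin's theorem \cite{Pon}, a bounded operator which is self-adjoint for such a form has an eigenvector $w$ whose eigenvalue $c$ satisfies $\Im c\ge0$. We show that $c$ is not real.

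Suppose $-1<c<1$. The coefficients $\varphi_n=(Gw)_{nj}$ satisfy
$$
\varphi_{n+1}+\varphi_{n-1}=2c\,(1-j^2/d_{nj})^{-1}\varphi_n.
$$
The transfer matrices have determinant 1 and are summable perturbations of a fixed elliptic matrix. So no non-zero solution tends to zero, a contradiction.

Suppose $c$ is real and $|c|\ge1$. With $\psi=D^{-1}w$ we have $(U-c)w+U''\psi=0$. For $\alpha>1$ the function $g=|U-\alpha c|$ is smooth and positive, and
$$
\int|(\partial_y+i\vartheta)\psi|^2+\frac{U''}{U-\alpha c}|\psi|^2=\int g^2\bigl|(\partial_y+i\vartheta)(\psi/g)\bigr|^2\ge0.
$$
Let $\alpha\downarrow1$. The second integrand is dominated by $|w\psi|$ and converges to $-w\bar\psi$. Since $w=D\psi$ we get $-a^2\int|\psi|^2\ge0$, again a contradiction.

Therefore $R(U)$ has the isolated eigenvalue $-ic$ with positive real part. It persists for nearby profiles. Since $s\ge0$ and $\mu_E$ has full support, the lemma follows.
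\end{proof}

\subsection{Proof of Theorem \ref{thm NS}}

The limit for each class follows from Theorem \ref{thm gen} and \eqref{dict}. By \eqref{upper}, both $\sqrt\nu\,\lambda_\Gamma(\nu)$ and $\int s_\Gamma\,d\mu_E$ are at most $C/\ell_\Gamma$. By Lemma \ref{lem unst}, one of the limits is positive. So for small $\nu$ both maxima over $\Gamma$ are attained in a fixed finite set of classes, and \eqref{main} follows. \qed

\subsection{Proof of Corollary \ref{cor}}

Here constants may depend on $\nu$. Extend $\bar\omega$ to negative times, and let $S(u,t)$ be the solution operator of \eqref{lin} on the whole mean zero space. Its norm grows at rate $\lambda$, because the modes on $\R p$ decay. Put $\eps=\lambda/4$ and define the stationary process
$$
Y_\theta=\sup_{u<t\le\theta}\frac{\|S(u,t)\|_{H^{-3/2}\to L^2}}{\bigl(1+(t-u)^{-3/4}\bigr)e^{\lambda(t-u)+\eps(\theta-u)}}.
$$

We claim $Y_0<\infty$ almost surely. Choose $t_0$ with $\E\log\|S(0,t_0)\|\le(\lambda+\eps/2)t_0$. Split $[u,t]$ into an initial piece of length between $\min(1,t-u)$ and $t_0+1$, complete intervals of the grid $t_0\Z$, and a final piece of length at most $t_0$. By Birkhoff's theorem the complete intervals contribute at most $\exp((\lambda+\eps/2)(t-u)+o(|u|))$. On the two end pieces the usual parabolic smoothing and energy estimates hold with constants $C\exp(C\sup_{[u,0]}|\bar\omega|^2)=e^{o(|u|)}$. This proves the claim.

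Let $v=\omega^\delta-\bar\omega$ and $w(t)=\delta S(0,t)w_0$. Then
$$
v(t)-w(t)=-\int_0^tS(u,t)({\cal K}v\cdot\nabla v)(u)\,du,
$$
and $\|{\cal K}v\cdot\nabla v\|_{H^{-3/2}}\le C\|v\,{\cal K}v\|_{L^{4/3}}\le C\|v\|^2$. Suppose that
\begin{equation}\label{record}
\|w(u)\|\le b\,e^{-(\lambda-\eps)(\theta-u)}\qquad\mbox{for }0\le u\le\theta.
\end{equation}
As long as $v$ obeys \eqref{record} with $2b$ in place of $b$, the integral has norm at most $C_2Y_\theta b^2e^{-(2\lambda-3\eps)(\theta-t)}$. A continuity argument therefore shows that
\begin{equation}\label{boot}
\|v(\theta)-w(\theta)\|\le C_2Y_\theta b^2\qquad\mbox{whenever }C_2Y_\theta b\le1/2.
\end{equation}

(i) Let $g(t)=\log\|S(0,t)w_0\|-(\lambda-\eps)t$. By Proposition \ref{prop erg}, $g(t)/t\to\eps$. Also $g'\le C|\bar\omega|$, and the running maximum of $g$ increases only at record times, where it equals $g$. The Cauchy--Schwarz inequality and the ergodic theorem show that the record times have lower density at least a non-random $c>0$.

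Choose $Y_*$ with $\PP(Y_0>Y_*)<c$. Almost surely there are arbitrarily large record times $\theta$ with $Y_\theta\le Y_*$. For each of them choose $\delta$ so that $\|w(\theta)\|=b:=1/(2C_2Y_*)$. These values of $\delta$ tend to zero, and \eqref{record} holds. By \eqref{boot}, $\|\Pi\omega^\delta(\theta)\|\ge b/2$.

(ii) Fix $\beta>0$ and take $\delta=e^{-(\lambda+\beta)\theta}$. By Proposition \ref{prop erg}, $\|w(\theta)\|=e^{-\beta\theta+o(\theta)}$, and \eqref{record} holds with $b=e^{-\beta\theta+o(\theta)}$. The law of $Y_\theta$ does not depend on $\theta$. So \eqref{boot} gives $\|\Pi\omega^\delta(\theta)\|\ge e^{-2\beta\theta}$ with probability tending to 1.

The event $\|\bar\omega(0)\|\le1/2$ has positive probability, and $\bar\omega(0)$ is independent of the future noise. Hence the supremum in (ii) at time $\theta$ is at least $ce^{-2\beta\theta}$ for large $\theta$. Since $\beta$ is arbitrary, the proof is complete. \qed

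\end{document}
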